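\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\sm}{\setminus}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title{Deterministic Hypergraph Mincut in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a mincut of a weighted hypergraph of size $p$ in $p^{1+o(1)}$ time, with no restriction on the rank. This extends Li's almost-linear time theorem from graphs to hypergraphs, where the previous deterministic bound was $\tO(np)$ for $n$ vertices. The same running time suffices to find a Steiner mincut, and to build a representation of all global mincuts.

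To obtain these results, we de-randomize the sampling of terminals in the isolating cuts method. Our main tool is a rule for discarding half of the terminals: order them, compute the cheapest cut separating each prefix from the rest, and keep either the terminals at which this value rises or those at which it falls, whichever are fewer. The rule works for every symmetric submodular function, and it reduces nontrivial minimization to $O(\log^2n)$ rounds of ordinary submodular minimization.
\end{abstract}

\section{Introduction}

A cut of a weighted hypergraph $G=(V,E,w)$ is a partition of $V$ into two nonempty sides. Its value is the total weight of the hyperedges that meet both sides, and a mincut is a cut of least value. We write $n=|V|$, and we call $p=n+\sum_{e\in E}|e|$ the \emph{size} of $G$. The \emph{rank} of $G$ is the largest cardinality of a hyperedge, so graphs have rank two.

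For graphs with $m$ edges, Karger~\cite{Kar00} gave a randomized near-linear time algorithm and asked for a deterministic one. Kawarabayashi and Thorup~\cite{KT19} found one for simple graphs, and Li and Panigrahi~\cite{LP20} reduced the weighted problem deterministically to polylogarithmically many max-flows. Li~\cite{Li21} then solved the weighted problem in deterministic $m^{1+o(1)}$ time. Henzinger, Li, Rao and Wang~\cite{HLRW24} improved this to $\tO(m)$,\footnote{The notation $\tO(\cdot)$ suppresses factors polylogarithmic in the input size.} and a recent preprint of Gholami and Hajiaghayi~\cite{GH26} gives $O(m+n)$. This leaves no room in the running time of Li's theorem. We address its hypothesis that every edge has two endpoints.

For hypergraphs, Klimmek and Wagner~\cite{KW96}, Queyranne~\cite{Que98}, and Mak and Wong~\cite{MW00} gave deterministic algorithms based on vertex orderings, with running time $O(np+n^2\log n)$. To our knowledge, this has remained the best deterministic bound for weighted hypergraphs of arbitrary rank. Chekuri and Xu~\cite{CX18} computed a representation of all mincuts within the same bound, and obtained time $O(p+\lambda n^2)$ for unweighted hypergraphs with mincut value $\lambda$.

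Randomized algorithms are much faster. Chekuri and Quanrud~\cite{CQ21} and Mukhopadhyay and Nanongkai~\cite{MN21} extended the isolating cuts method of~\cite{LP20,AKT21} to symmetric submodular functions. This gives a Monte Carlo algorithm for hypergraph mincut that succeeds with high probability using $O(\log^3n)$ max-flows. He, Huang and Saranurak~\cite{HHS24} gave a Monte Carlo algorithm for representing all mincuts with polylogarithmically many max-flows. Since max-flow now takes deterministic almost-linear time~\cite{BCK23}, the remaining use of randomness is in choosing the terminals to isolate.

Our main result removes this randomness, and it also saves a logarithmic factor in the number of max-flows. We state it for the more general Steiner problem. Given a set $T\subseteq V$ of terminals, a \emph{$T$-cut} is a cut with a terminal on each side.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a weighted hypergraph of size $p$ and a set $T$ of at least two terminals, finds a minimum $T$-cut in $p^{1+o(1)}$ time. It makes $O(\log^2|T|)$ max-flow calls on networks of size $O(p)$, and takes $O(p\log^2|T|)$ time outside of these calls.
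\end{theorem}

Li's theorem is the case of rank two and $T=V$. For Steiner cuts in graphs, a deterministic reduction to polylogarithmically many max-flows was given by Ding and Li~\cite{DL24}.

A hypergraph can have exponentially many mincuts, but they admit a tree-like representation of size $O(n)$~\cite{Cun83,Che99,FJ99}. We can compute such a representation as well; its precise form is given in Section~\ref{sec:all}.

\begin{theorem}\label{thm:all}
There is a deterministic algorithm that, given a connected weighted hypergraph of size $p$, computes an $O(n)$-size representation of all its mincuts in $p^{1+o(1)}$ time. It makes $O(\log^4n)$ max-flow calls on networks of size $O(p)$, and takes $\tO(p)$ time outside of these calls.
\end{theorem}

We do not obtain near-linear time, but the only obstacle to it is the max-flow subroutine. For Theorem~\ref{thm:main}, such a dependence is unavoidable, since the case $|T|=2$ is the hypergraph $s$--$t$ mincut problem. Whether the global problem can be solved faster than max-flow remains open.

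\subsection{Our Techniques}

The algorithms of~\cite{LP20,Li21,HLRW24} rely on the fact that the \emph{approximate} mincuts of a graph are few and highly structured. This fails in hypergraphs. If we add one very heavy hyperedge containing every vertex, then the mincuts stay the same, while every cut becomes a $(1+\epsilon)$-approximate mincut. Our approach therefore uses exact minimality throughout. It needs no expander decomposition, sparsifier or tree packing.

Let $S$ be one side of a mincut, chosen to be minimal under inclusion. The isolating cuts method finds a mincut once it is given a set $R$ of at least two terminals, exactly one of which lies in $S$. Randomized algorithms obtain $R$ by sampling. Like Li and Panigrahi~\cite{LP20}, we instead start with all terminals and repeatedly halve the set, making sure that $S$ does not lose all of its terminals at once.

\paragraph{The chain.}
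Order the terminals arbitrarily as $t_1,\ldots,t_k$, and let $X_i$ be the side of a cheapest cut whose terminals are exactly $t_1,\ldots,t_i$. These sets can be chosen to be nested, and all of them can be found with $O(\log k)$ max-flows. The \emph{increment} of $t_i$ is the change in cut value from $X_{i-1}$ to $X_i$.

\paragraph{One terminal.}
If $t_i$ is the only terminal in $S$, then $S$ lies inside $X_i\sm X_{i-1}$. These differences are disjoint, so one more max-flow searches all of them at once.

\paragraph{Many terminals.}
If $S$ has at least two terminals, we show that its first terminal has a positive increment and its last terminal has a negative one. So $S$ meets both sign classes, and we may keep whichever class is smaller.

\paragraph{All mincuts.}
The mincuts are arranged along a tree, which we dismantle from the leaves, in the manner of parallel tree contraction~\cite{MR85}. The halving rule finds the leaves. The signs of the increments then tell us where to look for the entire path above each leaf.

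\medskip
We are not aware of an earlier use of this halving rule, although its ingredients are classical. Nested minimizers are familiar from parametric max-flow~\cite{GGT89}. The increments form Edmonds' greedy vector~\cite{Edm70} for the function induced on the terminals. The property of $S$ that we use is that of the extreme sets of Watanabe and Nakamura~\cite{WN87}. The one-terminal case is a form of the isolating cuts lemma~\cite{LP20,AKT21,CQ21,MN21}, and the use of \emph{maximal} isolating cuts to represent all mincuts is due to~\cite{HHS24}.

\subsection{Preliminaries}

All hyperedges have at least two vertices. Their weights are positive integers and, as in~\cite{Li21}, are polynomially bounded. We identify a cut with either of its sides, so a $T$-cut is a set $X\subseteq V$ with $\emptyset\ne X\cap T\ne T$. Logarithms are in base two.

\subsubsection{Submodular Functions}

A function $f:2^V\to\mathbb R$ is \emph{symmetric} if $f(X)=f(V\sm X)$ for all $X$, and \emph{submodular} if for all $X,Y$,
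\begin{equation}\label{eq:sub}
f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y).
\end{equation}
The cut function of a hypergraph, where $f(X)$ is the weight of the hyperedges meeting both $X$ and $V\sm X$, has both properties. For any such function, $f(X)\ge f(\emptyset)=f(V)$, by applying \eqref{eq:sub} to $X$ and its complement. Applying \eqref{eq:sub} to $X$ and $V\sm Y$ gives
\begin{equation}\label{eq:pos}
f(X\sm Y)+f(Y\sm X)\le f(X)+f(Y).
\end{equation}

\begin{definition}[Instance, batch]
An \emph{instance} is a pair of sets $I\subseteq J\subseteq V$, and its \emph{free set} is $J\sm I$. To \emph{solve} it is to find a set $X$ minimizing $f(X)$ subject to $I\subseteq X\subseteq J$. A \emph{batch} is a collection of instances with pairwise disjoint free sets.
\end{definition}

Our main technical result is the following reduction.

\begin{theorem}\label{thm:reduction}
Let $f:2^V\to\mathbb R$ be symmetric and submodular, let $T\subseteq V$ with $|T|\ge2$, and let $\ell=\lceil\log|T|\rceil$. There is a deterministic algorithm that finds a $T$-cut minimizing $f$ by solving at most $\ell(\ell+3)/2$ batches and evaluating $f$ on $O(|T|)$ sets.
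\end{theorem}

\subsubsection{Reduction to Max-Flow}

We use the following max-flow algorithm as a black box.

\begin{theorem}[van den Brand et al.~\cite{BCK23}]\label{thm:flow}
There is a deterministic algorithm that computes an exact maximum flow in $m^{1+o(1)}$ time, in any directed network with at most $m$ arcs and integer capacities bounded by a polynomial in $m$.
\end{theorem}

The next lemma is proved in Section~\ref{sec:implement}.

\begin{lemma}\label{lem:implement}
Let $f$ be the cut function of a hypergraph of size $p$. Each batch in Theorem~\ref{thm:reduction} can be solved with one max-flow call on a network of size $O(p)$ with polynomially bounded integer capacities. All remaining work takes $O(p)$ time per batch.
\end{lemma}

These three statements together prove Theorem~\ref{thm:main}. We record two more consequences. The first concerns oracle complexity, where Queyranne's deterministic algorithm~\cite{Que98} uses $O(n^3)$ evaluations.

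\begin{corollary}
Let $f$ be a symmetric submodular function on $n$ elements with integer values in $[-M,M]$. A nonempty proper subset minimizing $f$ can be found in deterministic polynomial time with $O(n^2\log^2n\log(nM))$ evaluations.
\end{corollary}
\begin{proof}
Vaidya's deterministic cutting-plane method~\cite{Vai96}, applied to the Lov\'asz extension (see~\cite{LSW15}), solves an instance with $r$ free elements in polynomial time with $O(r^2\log(nM))$ evaluations. The values of $r$ in a batch sum to at most $n$. Now apply Theorem~\ref{thm:reduction} with $T=V$.
\end{proof}

The second concerns \emph{element connectivity}: in a graph with terminals $T$, find a minimum-weight set of edges and non-terminal vertices whose removal disconnects some two terminals.

\begin{corollary}
Element connectivity in an $m$-edge graph with polynomially bounded positive integer weights can be computed in deterministic $m^{1+o(1)}$ time.
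\end{corollary}
\begin{proof}
Give each edge a private copy of each of its non-terminal endpoints. Then replace each non-terminal vertex by a hyperedge of the same weight on all of its copies, omitting it if there are fewer than two copies. A set of elements disconnects two terminals exactly when the corresponding hyperedges do. The hypergraph has size $O(m)$, so Theorem~\ref{thm:main} applies.
\end{proof}

\section{All-Terminal Case}

As a warm-up, we describe the first halving step when every vertex is a terminal. It needs no flows, and nothing later depends on it.

Order the vertices arbitrarily. Say that a hyperedge \emph{starts} at its first vertex and \emph{ends} at its last. Let $y(v)$ be the weight starting at $v$ minus the weight ending at $v$. This is the change in cut value when $v$ is added to the set of all earlier vertices.

Let $S$ be an inclusion-minimal mincut with at least two vertices, and let $v$ be its last vertex. Removing $v$ from $S$ strictly increases the cut value. The hyperedges that enter the cut are those that contain $v$ and lie inside $S$, and all of them end at $v$. The hyperedges that leave the cut are those that meet $S$ only in $v$, and they include all hyperedges that start at $v$. Hence $y(v)<0$. Reversing the order shows that $y$ is positive at the first vertex of $S$.

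So either some single vertex is a mincut, or each of the sets $\{v:y(v)>0\}$ and $\{v:y(v)<0\}$ meets both sides of every mincut. One of these sets has at most $n/2$ vertices. To repeat the step, we must decide where the discarded vertices go, which is the purpose of the chain.

\section{General Case}\label{sec:general}

In this section, we prove Theorem~\ref{thm:reduction} and Lemma~\ref{lem:implement}. Until Section~\ref{sec:implement}, $f$ is an arbitrary symmetric submodular function.

\subsection{Chain Preliminaries}

Fix an ordered set $R=\{t_1,\ldots,t_k\}$ of $k\ge2$ terminals. For $0\le i\le k$, call a set $X$ \emph{$i$-feasible} if $X\cap R=\{t_1,\ldots,t_i\}$. Call it \emph{$i$-optimal} if it minimizes $f$ among the $i$-feasible sets. Note that $\emptyset$ is $0$-optimal and $V$ is $k$-optimal.

\begin{claim}\label{clm:uncross}
If $Y$ is $i$-optimal and $Z$ is $j$-optimal with $i\le j$, then $Y\cap Z$ is $i$-optimal and $Y\cup Z$ is $j$-optimal.
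\end{claim}
\begin{proof}
The two sets are $i$-feasible and $j$-feasible, respectively, so $f(Y\cap Z)\ge f(Y)$ and $f(Y\cup Z)\ge f(Z)$. By \eqref{eq:sub}, both inequalities are equalities.
\end{proof}

In particular, for each $i$ there is a largest $i$-optimal set, which contains all the others.

\begin{definition}[Chain]
A \emph{chain} for $R$ is a sequence $\emptyset=X_0\subseteq X_1\subseteq\cdots\subseteq X_k=V$ in which each $X_i$ is $i$-optimal. The \emph{layer} of $t_i$ is $X_i\sm X_{i-1}$, and the \emph{increment} of $t_i$ is $y_i=f(X_i)-f(X_{i-1})$.
\end{definition}

The layers partition $V$, and each contains exactly one terminal of $R$. The increments depend on the order of $R$ but not on the choice of chain. Symmetry of $f$ gives the following.

\begin{observation}\label{obs:reverse}
The complements $V\sm X_k,\ldots,V\sm X_0$ form a chain for the reverse order of $R$. In this chain, each terminal has the same layer as before and the negated increment.
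\end{observation}

\begin{lemma}\label{lem:chain}
A chain can be computed with $\lceil\log k\rceil$ batches. If every instance is answered with its largest solution, then $X_i$ is the largest $i$-optimal set for every $i\ge1$.
\end{lemma}
\begin{proof}
We maintain nested optimal sets $X_i$ for a set of \emph{known} indices, initially $0$ and $k$. For every two consecutive known indices $a<b$ with $b-a\ge2$, let $i=\lfloor(a+b)/2\rfloor$, and let $X_i$ be a solution to the instance
\[ I=X_a\cup\{t_{a+1},\ldots,t_i\},\qquad J=X_b\sm\{t_{i+1},\ldots,t_b\}. \]
This instance ranges over the $i$-feasible sets between $X_a$ and $X_b$. If $Y$ is any $i$-optimal set, then $(Y\cup X_a)\cap X_b$ is $i$-optimal by Claim~\ref{clm:uncross}, so $X_i$ is $i$-optimal. The free sets lie in the disjoint sets $X_b\sm X_a$, so the instances form a batch. After $r$ batches, consecutive known indices differ by at most $\lceil k/2^r\rceil$.

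For the second statement, assume inductively that $X_b$ is the largest $b$-optimal set, and let $Y$ be the largest $i$-optimal set. By Claim~\ref{clm:uncross}, $Y\cup X_a$ is $i$-optimal and $Y\cup X_b$ is $b$-optimal. Hence $X_a\subseteq Y\subseteq X_b$, and $Y$ is the largest solution to the instance.
\end{proof}

\subsection{One-Terminal Case}

\begin{lemma}\label{lem:one}
Suppose that $S\cap R=\{t_i\}$, and that $f(A)>f(S)$ for every $A\subsetneq S$ containing $t_i$. Then $S$ is contained in the layer of $t_i$.
\end{lemma}
\begin{proof}
The set $X_i\cup S$ is $i$-feasible, so $f(X_i\cup S)\ge f(X_i)$. By \eqref{eq:sub}, $f(X_i\cap S)\le f(S)$. Since $X_i\cap S$ contains $t_i$, it must equal $S$, so $S\subseteq X_i$. The same argument for the reversed chain of Observation~\ref{obs:reverse} gives $S\subseteq V\sm X_{i-1}$.
\end{proof}

\subsection{Many-Terminal Case}

The next lemma takes the place of random sampling.

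\begin{lemma}\label{lem:sign}
Suppose that $|S\cap R|\ge2$, and that $f(A)>f(S)$ for every $A\subseteq S$ that contains all but exactly one of the terminals in $S\cap R$. Let $t_a$ and $t_b$ be the first and last terminals in $S\cap R$. Then $y_a>0$ and $y_b<0$.
\end{lemma}
\begin{proof}
The set $X_{b-1}\cup S$ is $b$-feasible, and the set $X_{b-1}\cap S$ contains every terminal in $S\cap R$ except $t_b$. Therefore,
\[ f(X_b)\le f(X_{b-1}\cup S)\stackrel{\eqref{eq:sub}}{\le} f(X_{b-1})+f(S)-f(X_{b-1}\cap S)<f(X_{b-1}), \]
which says that $y_b<0$. In the reverse order, $t_a$ is the last terminal in $S\cap R$. Its increment there is negative by the same argument, and it equals $-y_a$ by Observation~\ref{obs:reverse}.
\end{proof}

\subsection{Combining the Two Cases}\label{sec:algorithm}

The algorithm sets $R_0=T$. For $j=0,1,\ldots$, as long as $|R_j|\ge2$, it performs the following iteration.
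\begin{enumerate}
\item Order $R_j$ arbitrarily as $t_1,\ldots,t_k$, and compute a chain using Lemma~\ref{lem:chain}.
\item For each $i$, solve the instance with $I=\{t_i\}$ and $J=X_i\sm X_{i-1}$. Call the solutions \emph{candidates}.
\item Let $R_{j+1}$ be the smaller of $\{t_i:y_i>0\}$ and $\{t_i:y_i<0\}$, breaking ties arbitrarily.
\end{enumerate}
It then outputs a candidate of least value.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The two sets in step~3 are disjoint, so $|R_{j+1}|\le|R_j|/2$. Step~2 is a single batch, so iteration $j$ uses at most $\ell-j+1$ batches, and the total is at most $\sum_{j=0}^{\ell-1}(\ell-j+1)=\ell(\ell+3)/2$. Iteration $j$ evaluates $f$ on $O(|R_j|)$ sets, for a total of $O(|T|)$.

A candidate from iteration $j$ contains exactly one of the at least two terminals in $R_j$, so it is a $T$-cut. It remains to show that some candidate attains the minimum value $\lambda$ of a $T$-cut.

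Take a $T$-cut of value $\lambda$. Inside each of its two sides, choose an inclusion-minimal $T$-cut of value $\lambda$, and call these disjoint sets $S$ and $S'$. Any proper subset of $S$ or $S'$ that meets $T$ is a $T$-cut, so by minimality its value exceeds $\lambda$. Thus Lemma~\ref{lem:sign} applies: if $S$ has at least two terminals in $R_j$, then it has at least one in $R_{j+1}$, and likewise for $S'$.

The last set in the sequence $R_0,R_1,\ldots$ has at most one element. So there is a first index $j$ at which one of $S$ and $S'$, say $S$, has at most one terminal in $R_j$. Both sets meet $R_j$, either because $j=0$ or by the previous paragraph. Hence $|R_j|\ge2$, iteration $j$ is performed, and $S\cap R_j$ is a single terminal $t_i$. By Lemma~\ref{lem:one}, $S$ lies in the layer of $t_i$. The candidate for $t_i$ therefore has value at most $f(S)=\lambda$.
\end{proof}

\subsection{Implementation on Hypergraphs}\label{sec:implement}

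\begin{proof}[Proof of Lemma~\ref{lem:implement}]
We use Lawler's network~\cite{Law73}. For an instance $(I,J)$ with free set $F$, create a source representing $I$, a sink representing $V\sm J$, and a node for each vertex of $F$. For each hyperedge $e$ that meets $F$, create nodes $e^-,e^+$ and an arc $e^-\to e^+$ of capacity $w(e)$. Add arcs $v\to e^-$ and $e^+\to v$ of infinite capacity for each node $v$ that represents a vertex of $e$. Here, infinity stands for a number exceeding the sum of all finite capacities.

Fix the set $X\cap F$ of free vertices on the source side. The cheapest placement of $e^-$ and $e^+$ costs $w(e)$ if $X$ cuts $e$, and zero otherwise. Hyperedges that miss $F$ contribute a constant to $f(X)$. So the minimum cuts of the network, restricted to $F$, give exactly the solutions to the instance.

The network has size $O(1+|F|+\sum_e|e\cap F|)$. Since the free sets in a batch are disjoint and there are at most $n$ instances, the networks have total size $O(p)$. We identify all of their sources and all of their sinks, and make one max-flow call. This gives a maximum flow in each network. The nodes that cannot reach the sink in the residual graph give the largest solution to each instance.

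To build the networks, we must know whether $e$ meets $I$ and whether it meets $V\sm J$. In every batch, the known sets $X_i$ divide $V$ into an ordered sequence of blocks, and each free set consists of the vertices of one block that are outside the current terminal set. We store only the block of each vertex. In Lemma~\ref{lem:chain}, $e$ meets $I$ exactly when it meets an earlier block or contains one of $t_{a+1},\ldots,t_i$, and the test for $V\sm J$ is symmetric. In step~2, $e$ meets $I$ when it contains $t_i$, and it meets $V\sm J$ when it meets another block. All of these tests for $e$ take $O(|e|)$ time in total.

Finally, each hyperedge $e$ that meets more than one layer contributes $w(e)$ to the increment of its first layer and $-w(e)$ to that of its last. This gives all increments in $O(p)$ time. The candidates of one iteration are disjoint, so one scan of the hyperedges gives their values.
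\end{proof}

\section{Representing All Mincuts}\label{sec:all}

In this section, we prove Theorem~\ref{thm:all}. Let $f$ be the cut function of a connected hypergraph, and compute its mincut value $\lambda$ by Theorem~\ref{thm:main}. Fix a root $s\in V$, and call a nonempty set $X\subseteq V\sm\{s\}$ \emph{tight} if $f(X)=\lambda$. Every mincut has exactly one tight side. Two sets \emph{overlap} if they intersect and neither contains the other. From \eqref{eq:sub} and \eqref{eq:pos}, we get the following standard fact.

\begin{fact}\label{fact:tight}
If tight sets $X$ and $Y$ overlap, then $X\cap Y$, $X\cup Y$, $X\sm Y$ and $Y\sm X$ are tight.
\end{fact}

Let $\mathcal F$ consist of the tight sets, the set $V\sm\{s\}$, and its singletons. This family is closed under the same four operations on overlapping members, so the following theorem applies to it.

\begin{theorem}[Chein, Habib and Maurer~\cite{CHM81}]\label{thm:partitive}
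Let $\mathcal F$ be a family of nonempty subsets of $U$ that contains $U$ and all singletons, and is closed under union, intersection and difference of overlapping members. Call a member \emph{strong} if it overlaps no member. The strong members form a tree under inclusion. Its internal nodes can be labeled \emph{prime}, \emph{complete}, or \emph{linear} (with an order on the children), so that $\mathcal F$ consists exactly of the strong members, the nonempty unions of children of a complete node, and the nonempty unions of consecutive children of a linear node.
\end{theorem}

Our representation is this labeled tree, together with a mark on each singleton and on $V\sm\{s\}$ saying whether it is tight. We first compute a maximal non-overlapping subfamily of $\mathcal F$, and then recover the tree from it.

The algorithm contracts tight sets as it proceeds. After a contraction, we remove repeated vertices from hyperedges, discard hyperedges with one vertex, and merge parallel edges of size two. The size does not increase, and every cut still has value at least $\lambda$. The next two subsections apply to any such contracted hypergraph.

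\subsection{Growing Tight Sets}

Let $t\in B\subseteq V\sm\{s\}$, and consider the tight sets $X$ with $t\in X\subseteq B$. A \emph{tower} for $(t,B)$ is a sequence $Y_1\subsetneq\cdots\subsetneq Y_r$ of such sets, running from the smallest one to the largest one, such that none of these tight sets separates two vertices in the same difference $Y_{q+1}\sm Y_q$. The tower is empty if there are no such sets. Note that any such tight set that is comparable to every $Y_q$ is itself in the tower. We store a tower by its differences.

\begin{lemma}\label{lem:grow}
Let $R$ contain $s$ and at least one other vertex. With $O(\log n)$ max-flows, we can compute for each $t\in R\sm\{s\}$ a set $B_t$ with $B_t\cap R=\{t\}$ and a tower for $(t,B_t)$, such that:
\begin{enumerate}
\item every vertex lies in at most two of the sets $B_t$; and
\item if $S$ is tight and $S\cap R=\{t\}$, then $S\cap B_t$ is tight, and $S\sm B_t$ is tight or empty.
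\end{enumerate}
\end{lemma}
\begin{proof}
Order $R$ arbitrarily. For this order and for its reverse, compute the chain of largest optimal sets by Lemma~\ref{lem:chain}. By Observation~\ref{obs:reverse}, each terminal $t$ has a nonnegative increment in at least one of the two orders. Let $B_t$ be its layer in such an order. Property~1 is immediate.

For property~2, work in that order and write $t=t_i$. The set $X_i\cap S$ contains $t$ but not $s$, so its value is at least $\lambda$. By \eqref{eq:sub}, $f(X_i\cup S)\le f(X_i)$. So $X_i\cup S$ is $i$-optimal, and $S\subseteq X_i$ because $X_i$ is the largest such set. It follows that $S\cap B_t=S\sm X_{i-1}$ and $S\sm B_t=S\cap X_{i-1}$. Since $X_{i-1}\sm S$ is $(i-1)$-feasible and $X_{i-1}\cup S$ is $i$-feasible,
\begin{align*}
f(S\sm X_{i-1})&\stackrel{\eqref{eq:pos}}{\le} f(S)+f(X_{i-1})-f(X_{i-1}\sm S)\le\lambda,\\
f(S\cap X_{i-1})&\stackrel{\eqref{eq:sub}}{\le} f(S)+f(X_{i-1})-f(X_{i-1}\cup S)\le\lambda-y_i\le\lambda.
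\end{align*}
The first set contains $t$, and neither contains $s$, so property~2 follows.

The instances $(\{t\},B_t)$ form two batches, which we solve as in Section~\ref{sec:implement}. If the optimum of an instance exceeds $\lambda$, its tower is empty. Otherwise, its solutions are the tight sets between $\{t\}$ and $B_t$. The minimum cuts of its network are the node sets that contain the source, omit the sink, and have no outgoing residual arc~\cite{PQ80}. Start from the smallest such set, and add the remaining strongly connected components that cannot reach the sink, one at a time, in reverse topological order. Every set obtained is a minimum cut, and no minimum cut splits a component. Restricting to the original vertices and dropping repetitions gives a tower in linear time.
\end{proof}

\subsection{Finding the Cores}

A \emph{core} is a set that is inclusion-minimal among the tight sets with at least two vertices. By Fact~\ref{fact:tight}, a core with at least three vertices overlaps no tight set: otherwise it would split into two tight sets, one of which has at least two vertices.

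\begin{lemma}\label{lem:cores}
With $O(\log^3n)$ max-flows, we can compute a family of disjoint cores such that every core intersects one of them.
\end{lemma}
\begin{proof}
We begin with the cores of size two. Let $\{u,v\}$ be tight. Let $a$ be the weight of the edge $\{u,v\}$, or zero if there is none, and let $b$ be the weight of the larger hyperedges containing both $u$ and $v$. Let $c_u$ and $c_v$ be the weights of the other hyperedges at $u$ and at $v$. Then
\[ b+c_u+c_v=\lambda\le f(\{u\})=a+b+c_u, \]
so $c_v\le a$, and symmetrically $c_u\le a$.

If $a=0$, then $u$ and $v$ lie in the same hyperedges and have degree $\lambda$. Conversely, any two non-root vertices with these properties form a tight pair. We group such vertices by sorting their incidence lists. If $a>0$, then the edge $\{u,v\}$ carries at least half of the weight of the size-two edges at each endpoint. Each vertex lies in at most two such edges, so we can test all of them in $O(p)$ time by scanning incidence lists. We now pair up vertices within each group, and then greedily add tight edges disjoint from the pairs chosen so far. This gives a family of disjoint tight pairs that intersects every tight pair.

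For the larger cores, compute the sets $R_0,R_1,\ldots$ of Section~\ref{sec:algorithm} with $T=V$, and number the vertices in binary. For each $j$, each bit position and each bit value, let $R$ consist of $s$ and the vertices of $R_j$ with that value in that position. If $|R|\ge2$, apply Lemma~\ref{lem:grow} to $R$. From each tower, list its smallest set with at least two vertices, if there is one. There are $O(\log^2n)$ choices of $R$, and the listed sets have total size $O(n\log^2n)$.

We claim that every core $S$ with $|S|\ge3$ is listed. Suppose that $|S\cap R_j|\ge3$. A subset of $S$ that misses exactly one of these terminals is proper and has at least two vertices, so its value exceeds $\lambda$. By Lemma~\ref{lem:sign}, $S$ meets $R_{j+1}$. Therefore $|S\cap R_j|\in\{1,2\}$ for some $j$, and one of our sets $R$ meets $S$ in a single vertex $t$. If $S\sm B_t$ were nonempty, Lemma~\ref{lem:grow} would split $S$ into two tight sets, which is impossible. So $S\subseteq B_t$. Every set in the tower of $t$ intersects $S$ without overlapping it, so $S$ belongs to the tower. Being a core, it is the set that we list.

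Starting from the chosen pairs, scan the listed sets in order of increasing size, and choose each one that is disjoint from all sets chosen so far. Every core then intersects a chosen set. A listed set that is not a core properly contains a core, which is either a pair or a smaller listed set. That core already intersects a chosen set when the listed set is scanned, so only cores are chosen.
\end{proof}

\subsection{Contracting in Phases}

We repeat the following phase. Each set that we \emph{record} is understood as a set of original vertices.
\begin{enumerate}
\item Apply Lemma~\ref{lem:cores}, and stop if there are no cores. Otherwise, record each chosen core and contract it into a vertex, called a \emph{seed}.
\item Apply Lemma~\ref{lem:grow}, where $R$ consists of $s$ and the seeds of this phase. The tower of each seed $t$ begins with $\{t\}$.
\item Process the seeds in any order. For seed $t$, remove from each set in its tower all vertices in the sets $M_{t'}$ of previously processed seeds. Record the resulting sets, and call the largest one $M_t$. Finally, contract each of the disjoint sets $M_t$.
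\end{enumerate}
In step~3, we subtract from a tight set containing $t$ but not $t'$ a tight set containing $t'$ but not $t$. By Fact~\ref{fact:tight}, the result is tight. So all recorded sets are tight, and after dropping repetitions, the sets recorded for $t$ form a tower for $(t,M_t)$. We also have the following, because every tight set with at least two vertices contains a core.

\begin{observation}\label{obs:seed}
After step~1, every tight set that contains no seed is a single vertex.
\end{observation}

\begin{claim}\label{clm:phases}
There are $O(\log n)$ phases.
\end{claim}
\begin{proof}
Consider a seed $t$ of phase $j$. At step~2, let $S_t$ be the union of all tight sets whose only seed is $t$. This union is tight by Fact~\ref{fact:tight}. By Lemma~\ref{lem:grow}, $S_t\cap B_t$ is tight, so it lies in the largest set of the tower of $t$. The set $S_t\sm B_t$ is empty or is tight with no seed, so it has at most one vertex. Hence at most one vertex of $S_t$ lies outside all of the sets $M_{t'}$. At the start of phase $j+1$, a tight set that includes exactly one seed $t$ of phase $j$ therefore has at most two vertices, namely the contracted $M_t$ and one other. A tight set that includes no seed of phase $j$ has one vertex, by Observation~\ref{obs:seed}.

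Now take a core chosen in phase $j+2$. By Observation~\ref{obs:seed}, it includes a seed of phase $j+1$, and it has at least one more vertex. That seed was formed from at least two vertices, so the core corresponds to a tight set with at least three vertices at the start of phase $j+1$. It therefore includes at least two seeds of phase $j$. The chosen cores are disjoint, so the number of seeds at least halves every two phases.
\end{proof}

Let $\mathcal L$ consist of the recorded sets, the set $V\sm\{s\}$, and its singletons. By construction, no two members of $\mathcal L$ overlap.

\begin{claim}\label{clm:maximal}
Every member of $\mathcal F$ that overlaps no member of $\mathcal L$ belongs to $\mathcal L$.
\end{claim}
\begin{proof}
Let $X$ be a tight set with at least two vertices that overlaps no recorded set. At all times, $X$ is either a union of current vertices or contained in one of them. There are no cores at the end, so $X$ is eventually contained in one vertex. Consider the contraction that first makes this true. Just before it, $X$ is a tight set with at least two current vertices, and it lies inside the set being contracted. If that set is a core, then $X$ equals it. If it is a set $M_t$, then $t\in X$ by Observation~\ref{obs:seed}. So $X$ is comparable to every set in the tower for $(t,M_t)$, and hence belongs to that tower.
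\end{proof}

\subsection{Recovering the Tree}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Lemma~\ref{lem:cores} and Claim~\ref{clm:phases}, we obtain the inclusion tree of $\mathcal L$ with $O(\log^4n)$ max-flows and $\tO(p)$ additional time. By Claim~\ref{clm:maximal}, $\mathcal L$ contains every strong member of $\mathcal F$, and its other members refine each complete or linear node of Theorem~\ref{thm:partitive} into a binary tree. For a linear node, this binary tree respects the order of the children.

It remains to undo these refinements. Consider a set $X\in\mathcal L$ that has exactly two children $A,B$ and exactly one sibling $C$; every non-strong member of $\mathcal L$ has this form. The sets $A\cup C$ and $B\cup C$ both overlap $X$, and there are three possibilities.
\begin{itemize}
\item If $X$ is strong, then neither set is tight.
\item If $X$ is a non-strong set refining a complete node, then both sets are tight.
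\item If $X$ is a non-strong set refining a linear node, then exactly one is tight, and it tells us which of $A$ and $B$ is adjacent to $C$ in the order.
\end{itemize}
So the values $f(A\cup C)$ and $f(B\cup C)$ tell us which sets to merge into their parents and how to label the merged nodes. They also give the order at each linear node, working from the top of its binary tree down. All remaining nodes can be labeled prime.

To compute these values, we use the identity
\[ f(A\cup C)=f(A)+f(C)-\sum_{e\text{ meets }A\text{ and }C}w(e)\bigl(1+\mathbf 1[e\subseteq A\cup C]\bigr), \]
in which each of $f(A)$ and $f(C)$ is either $\lambda$ or a vertex degree. Order the vertices by a depth-first traversal of $\mathcal L$, so that every member of $\mathcal L$ is an interval, and sort each hyperedge in this order. If $e$ meets both $A$ and $C$, then the parent of $X$ is the lowest common ancestor of two consecutive vertices of $e$. There are fewer than $|e|$ such ancestors. At each one, a constant number of binary searches in $e$ determines the contribution of $e$ to the sums at that node. The total time is $\tO(p)$.

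The marks on the singletons and on $V\sm\{s\}$ are read off from the vertex degrees. Theorem~\ref{thm:flow} then gives a total running time of $p^{1+o(1)}$.
\end{proof}

\begin{thebibliography}{HLRW24}

\bibitem[AKT21]{AKT21}
A.~Abboud, R.~Krauthgamer, and O.~Trabelsi.
Subcubic algorithms for Gomory--Hu tree in unweighted graphs.
In \emph{STOC}, 2021.

\bibitem[BCK+23]{BCK23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow.
In \emph{FOCS}, 2023.

\bibitem[Che99]{Che99}
E.~Cheng.
Edge-augmentation of hypergraphs.
\emph{Mathematical Programming}, 84, 1999.

\bibitem[CHM81]{CHM81}
M.~Chein, M.~Habib, and M.~C.~Maurer.
Partitive hypergraphs.
\emph{Discrete Mathematics}, 37, 1981.

\bibitem[CQ21]{CQ21}
C.~Chekuri and K.~Quanrud.
Isolating cuts, (bi-)submodularity, and faster algorithms for connectivity.
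In \emph{ICALP}, 2021.

\bibitem[Cun83]{Cun83}
W.~H.~Cunningham.
Decomposition of submodular functions.
\emph{Combinatorica}, 3, 1983.

\bibitem[CX18]{CX18}
C.~Chekuri and C.~Xu.
Minimum cuts and sparsification in hypergraphs.
\emph{SIAM Journal on Computing}, 47, 2018.

\bibitem[DL24]{DL24}
M.~Ding and J.~Li.
Deterministic minimum Steiner cut in maximum flow time.
In \emph{ESA}, 2024.

\bibitem[Edm70]{Edm70}
J.~Edmonds.
Submodular functions, matroids, and certain polyhedra.
In \emph{Combinatorial Structures and Their Applications}, 1970.

\bibitem[FJ99]{FJ99}
T.~Fleiner and T.~Jord\'an.
Coverings and structure of crossing families.
\emph{Mathematical Programming}, 84, 1999.

\bibitem[GGT89]{GGT89}
G.~Gallo, M.~D.~Grigoriadis, and R.~E.~Tarjan.
A fast parametric maximum flow algorithm and applications.
\emph{SIAM Journal on Computing}, 18, 1989.

\bibitem[GH26]{GH26}
I.~Gholami and M.~Hajiaghayi.
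Linear minimum cut and near-linear single-source shortest paths.
arXiv:2611.34911, 2026.

\bibitem[HHS24]{HHS24}
Z.~He, S.-E.~Huang, and T.~Saranurak.
Cactus representations in polylogarithmic max-flow via maximal isolating mincuts.
In \emph{SODA}, 2024.

\bibitem[HLRW24]{HLRW24}
M.~Henzinger, J.~Li, S.~Rao, and D.~Wang.
Deterministic near-linear time minimum cut in weighted graphs.
In \emph{SODA}, 2024.

\bibitem[Kar00]{Kar00}
D.~R.~Karger.
Minimum cuts in near-linear time.
\emph{Journal of the ACM}, 47, 2000.

\bibitem[KT19]{KT19}
K.~Kawarabayashi and M.~Thorup.
Deterministic edge connectivity in near-linear time.
\emph{Journal of the ACM}, 66, 2019.

\bibitem[KW96]{KW96}
R.~Klimmek and F.~Wagner.
A simple hypergraph min cut algorithm.
Technical Report B 96-02, Freie Universit\"at Berlin, 1996.

\bibitem[Law73]{Law73}
E.~L.~Lawler.
Cutsets and partitions of hypergraphs.
\emph{Networks}, 3, 1973.

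\bibitem[Li21]{Li21}
J.~Li.
Deterministic mincut in almost-linear time.
In \emph{STOC}, 2021.

\bibitem[LP20]{LP20}
J.~Li and D.~Panigrahi.
Deterministic min-cut in poly-logarithmic max-flows.
In \emph{FOCS}, 2020.

\bibitem[LSW15]{LSW15}
Y.~T.~Lee, A.~Sidford, and S.~C.-W.~Wong.
A faster cutting plane method and its implications for combinatorial and convex optimization.
In \emph{FOCS}, 2015.

\bibitem[MN21]{MN21}
S.~Mukhopadhyay and D.~Nanongkai.
A note on isolating cut lemma for submodular function minimization.
arXiv:2103.15724, 2021.

\bibitem[MR85]{MR85}
G.~L.~Miller and J.~H.~Reif.
Parallel tree contraction and its application.
In \emph{FOCS}, 1985.

\bibitem[MW00]{MW00}
W.-K.~Mak and D.~F.~Wong.
A fast hypergraph min-cut algorithm for circuit partitioning.
\emph{Integration, the VLSI Journal}, 30, 2000.

\bibitem[PQ80]{PQ80}
J.-C.~Picard and M.~Queyranne.
On the structure of all minimum cuts in a network and applications.
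\emph{Mathematical Programming Study}, 13, 1980.

\bibitem[Que98]{Que98}
M.~Queyranne.
Minimizing symmetric submodular functions.
\emph{Mathematical Programming}, 82, 1998.

\bibitem[Vai96]{Vai96}
P.~M.~Vaidya.
A new algorithm for minimizing convex functions over convex sets.
\emph{Mathematical Programming}, 73, 1996.

\bibitem[WN87]{WN87}
T.~Watanabe and A.~Nakamura.
Edge-connectivity augmentation problems.
\emph{Journal of Computer and System Sciences}, 35, 1987.

\end{thebibliography}

\end{document}
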